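\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Aff}{\operatorname{Aff}}

\begin{document}

\title{Light cones, quaternions and the non-abelian Green-Lazarsfeld set.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

This paper proves a generic vanishing theorem for the first cohomology of a
K\"ahler group, in which the coefficients run through irreducible
representations of unbounded dimension. We begin with the definitions.

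Let $X$ be a compact connected K\"ahler manifold and $\Gamma=\pi_1(X)$. A
\emph{pencil} is a holomorphic surjection $\pi:X\to\Sigma$ with connected
fibers onto a curve which, marked with the multiplicities of the fibers, is a
hyperbolic orbifold. It induces a surjection
$\Gamma\to\pi_1^{\rm orb}(\Sigma)$. Let $\sigma$ be an irreducible complex
representation of $\Gamma$, of finite dimension $d_\sigma$. If $\sigma$ factors
through $\pi_1^{\rm orb}(\Sigma)$, let
$H^1_\pi(\sigma)=H^1(\pi_1^{\rm orb}(\Sigma),\sigma)\subset H^1(\Gamma,\sigma)$;
otherwise let $H^1_\pi(\sigma)=0$. Put
\[
s(\sigma)=\dim\Big(H^1(\Gamma,\sigma)\Big/\sum_\pi H^1_\pi(\sigma)\Big),
\]
and call $\sigma$ \emph{sporadic} if $s(\sigma)\neq0$.

The characters with $H^1(\Gamma,\chi)\ne0$ form the Green-Lazarsfeld set. By
the work of Green-Lazarsfeld [GL], Beauville [Be], Simpson [Si2] and Campana
[Ca], all of them come from pencils, apart from finitely many torsion
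characters. Delzant [De] gave a proof, based on actions on trees, which is valid
over any field. There are recent extensions to rank two [Tr] and to the twists
of a fixed representation [LS].

These results concern a variety of representations of fixed dimension. Now the
characters of $\Gamma$ are the irreducible representations of its abelian
quotients. If $\Gamma$ maps instead onto a finite simple group, or Zariski
densely to a simple algebraic group, the irreducible representations of the
target form a discrete set, and there is no parameter to deform. Is it still
true that most of them have no first cohomology? For cocompact lattices and
representations of the ambient semisimple group, this is a theorem of
Raghunathan [Ra]. For an arbitrary K\"ahler group, the theorems of Gromov [Gr]
and L\"uck [L\"u] show that the first Betti number grows sublinearly in a
residual tower, unless $\Gamma$ is a cocompact Fuchsian group up to a finite
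kernel. This does not force any individual cohomology group to vanish.

We answer the question for every K\"ahler group. For a finite set $S$ of
isomorphism classes of irreducible representations, write
\[
|S|=\sum_{\sigma\in S}d_\sigma^2,\qquad
b_i(S)=\sum_{\sigma\in S}d_\sigma\dim H^i(\Gamma,\sigma),\qquad
b_1^\pi(S)=\sum_{\sigma\in S}d_\sigma\dim H^1_\pi(\sigma).
\]
Let $S\otimes S$ be the set of irreducible constituents of the representations
$\sigma\otimes\tau$, for $\sigma,\tau\in S$.

\paragraph{Theorem.} \emph{Let $S$ be a finite set of irreducible complex
representations of $\Gamma$, closed under duality. Either
\[
b_1(S)^2\leqslant 6\,b_2(S\otimes S),
\]
or there is a pencil $\pi$ such that
$\big(b_1(S)-b_1^\pi(S)\big)^2\leqslant\frac32\,b_2(S\otimes S)$. In particular,
if $\Gamma$ has a finite presentation with $r$ relations, then}
\begin{equation}\label{main}
\sum_{\sigma\in S}d_\sigma\,s(\sigma)\leqslant\sqrt{6r\,|S\otimes S|}.
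\end{equation}

The representations need not be unitary, rigid, or of Hodge type.

\paragraph{Corollary A.} \emph{Let $\Gamma\to G$ be a Zariski dense homomorphism
to a connected complex reductive group of rank $l\geqslant1$, and let
$V_\lambda$ be the irreducible $G$-module of highest weight $\lambda$. Then
\[
\sum_{|\lambda|\leqslant R}\dim V_\lambda\cdot s(V_\lambda)=O(R^{\dim G/2}).
\]
For each $\varepsilon>0$, only $O(R^{l/2})$ of the dominant weights of norm at
most $R$ and at distance at least $\varepsilon R$ from the walls are sporadic.
Hence $H^1(\Gamma,V_\lambda)$ comes from pencils for a set of weights of density
one. If $G$ is simple and adjoint, and the homomorphism does not factor through
a pencil, then $H^1(\Gamma,V_\lambda)=0$ for a set of weights of density one.}

\paragraph{Corollary B.} \emph{Let $X'\to X$ be a connected unramified Galois
cover with finite group $G$. Then
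$\sum d_\sigma s(\sigma)\leqslant\sqrt{6r|G|}$, the sum being taken over the
irreducible representations of $G$. If $X$ has no pencil, then
$b_1(X')\leqslant\sqrt{6r|G|}$.}

\paragraph{Corollary C.} \emph{The order $m$ of a sporadic torsion character
satisfies $\varphi(m)^2\leqslant6rm$, where $\varphi$ is Euler's function. Thus
$m\leqslant r^{1+o(1)}$, and $m\leqslant6r+1$ if $m$ is prime.}

\paragraph{Remarks.} a) The square root is what produces vanishing. For
instance, $PSL_2(\mathbb F_q)$ has at least $q/2$ irreducible representations,
and by Corollary B only $O(\sqrt q)$ of them are sporadic, whatever the
surjection $\Gamma\to PSL_2(\mathbb F_q)$. Power savings for Betti numbers are
known for congruence covers of arithmetic ball quotients, by automorphic methods
[SX], [Ma]. Corollary B needs no arithmetic hypothesis, and $X'$ itself is
allowed to have pencils. Its exponent is optimal (Example \ref{ex1}).

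b) Corollary C makes effective the finite set in the theorem of Beauville,
Simpson, Campana and Delzant. The lengths of the relations play no role. For
prime orders the bound is asymptotically optimal within a factor $3$ (Example
\ref{ex2}).

c) For $S=\{1\}$ the theorem is a quadratic inequality of Castelnuovo-de
Franchis type. The classical inequalities are linear; see [Cat], [Am], and [DL]
for recent work on the borderline case.

d) We treat only $H^1$, and we bound the sporadic set without classifying it.
Unlike [De], our method requires coefficients of characteristic zero.

\medskip
The proof uses the harmonic bundles of Corlette and Simpson [Co], [Si1], with
coefficients in the ring of functions on the monodromy group, as in Hain's work
[Ha]. The quaternionic structure on $H^1$ is the one behind the hyper-K\"ahler
structure of character varieties. In paragraph 2 we show that the same operator
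puts a Lorentzian form on $H^2$, and that each class in $H^1$ determines a null
vector. Paragraph 3 proves the inequality when no null ray accounts for more than
half of $H^1$. Paragraph 4 constructs a pencil in the opposite case. Paragraph 5
contains the proofs of the statements above.

\section{From a twisted $1$-form to a null vector.}

Let $\kappa$ be a K\"ahler form on $X$, $J$ the complex structure, and
$\tilde X$ the universal cover. Replacing $X$ by $X\times\mathbb P^1$ changes
neither $\Gamma$ nor the pencils, so we assume $n=\dim X\geqslant2$.

\subsection{The local system of regular functions.}

Fix a Zariski dense homomorphism $\rho:\Gamma\to G$ to a complex reductive
group, possibly disconnected or finite, and a maximal compact subgroup
$K\subset G$. Let $\cR=\C[G]$. Left translation makes $\cR$ a local system of
commutative algebras on $X$, with $H^0(X,\cR)=\C$. Right translation
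$(R_gf)(g')=f(g'g)$ gives an action of $G$ on this local system. Every form with
values in $\cR$ is understood to take its values in a finite dimensional
sub-bimodule. We view it as a family of complex forms $\alpha(g)$ on $\tilde X$,
with $\gamma^*\alpha(g)=\alpha(\rho(\gamma)^{-1}g)$. The bi-invariant projection
$\av:\cR\to\C$ is the mean over any coset $gK$.

By [Co] and the Siu-Sampson formula, there is an equivariant pluriharmonic map
$u:\tilde X\to G/K$. We regard $u(x)$ as a subset of $G$; it is Zariski dense.
For $f\in\cR$, let $f^*$ be the regular function equal to $\bar f$ on $u(x)$.
This defines an antilinear algebra involution of the bundle $\cR$, and
$\av(f_1f_2^*)$ is its harmonic metric. We extend $*$ to forms by complex
conjugation.

\begin{definition}
For a form $\alpha$ of type $(p,q)$ with values in $\cR$, let
$j\alpha=i^{p-q}\alpha^*$.
\end{definition}

The operator $j$ is antilinear, isometric and multiplicative. It commutes with
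$K$, and $j^2=(-1)^k$ in degree $k$. For a $1$-form, $v\in T_x\tilde X$ and
$g\in u(x)$, we have
\begin{equation}\label{j}
(j\alpha)(g)(v)=-\overline{\alpha(g)(Jv)}.
\end{equation}

Write the flat connection as $d=\partial+\bar\partial+\vartheta+\bar\vartheta$,
where $\partial+\bar\partial$ is unitary and $\vartheta$ is the Higgs field. Put
$D'=\partial+\bar\vartheta$ and $D''=\bar\partial+\vartheta$. We use the
following facts from [Si1, \S\S1--2].

\begin{enumerate}
\item[(H1)] The operators $d$ and $d^c=i(D'-D'')$ have the same Laplacian, which
commutes with the contraction $\Lambda$ by $\kappa$. A $1$-form is harmonic if and
only if it is killed by $d$ and $d^c$.
\item[(H2)] Passing to $(\bar\partial,\vartheta)$ is an equivalence of tensor
categories between semisimple local systems and polystable Higgs bundles with
vanishing Chern classes. The cohomologies of $d$ and $D''$ are naturally
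isomorphic, compatibly with products. For constant coefficients this is the
Hodge decomposition.
\end{enumerate}

The bilinear form $\av(f_1f_2)$ is flat, so conjugating $d$ by $*$ gives the
adjoint connection $\partial+\bar\partial-\vartheta-\bar\vartheta$. Hence
$j^{-1}dj=d^c$. By (H1), $j$ preserves harmonic forms and commutes with the
harmonic projection; in this way it acts on cohomology. In particular the space
$\cH\simeq H^1(X,\cR)$ of harmonic $1$-forms is a vector space over the
quaternions $\C\oplus\C j$. \emph{All dimensions below are complex dimensions,
unless otherwise stated.}

The map $u$ and the forms in $\cH$ are real analytic. Indeed their equations do
not involve $\kappa$, so they are locally harmonic for a flat metric.

\subsection{The index theorem.}

For $a,b\in H^2(X,\cR)$, put
\[
Q(a,b)=\int_X\av(a\wedge b)\wedge\kappa^{n-2}.
\]
Since $Q(ja,jb)=\overline{Q(a,b)}$, this symmetric form is real on the space
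$L\subset H^2(X,\cR)$ of classes fixed by $j$. For constant coefficients, $L$
consists of the real $(1,1)$-classes plus $i$ times the real classes of type
$(2,0)+(0,2)$.

\begin{lemma}\label{index}
The form $Q$ is Lorentzian on $L$: one has $Q(\kappa,\kappa)>0$, and $Q$ is
negative definite on $\kappa^\perp$.
\end{lemma}

\begin{proof}
Let $a=ja$ be harmonic and orthogonal to $\kappa$. The section $\Lambda a$ is
harmonic, hence belongs to $H^0(X,\cR)=\C$. It vanishes because $Q(a,\kappa)=0$.
So $a$ is primitive. For $g\in u(x)$, the form $a\wedge ja\wedge\kappa^{n-2}$
equals
\[
\big(-a^{2,0}\wedge\overline{a^{2,0}}+a^{1,1}\wedge\overline{a^{1,1}}
-a^{0,2}\wedge\overline{a^{0,2}}\big)\wedge\kappa^{n-2}
\]
at $(x,g)$. By the pointwise Hodge-Riemann relations it is negative where
$a(g)\neq0$.
\end{proof}

Call $b\in L$ a \emph{null vector} if $Q(b,b)=0$ and $Q(b,\kappa)>0$; it spans a
\emph{null ray} $\mathbb R_{\geqslant0}\,b$. We recall three properties of
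Lorentzian forms. Two null vectors satisfy $Q(b,b')\geqslant0$, with equality
exactly when they span the same ray. The form is negative semidefinite on the
orthogonal of a null vector. If $Q(\theta,\theta)>0$, then
$Q(a,a)Q(\theta,\theta)\leqslant Q(a,\theta)^2$ for all $a\in L$.

\subsection{The subspace attached to a null ray.}

For $0\neq\alpha\in\cH$, the form $\beta_\alpha=\alpha\wedge j\alpha$ is closed,
fixed by $j$, and of square zero. By \eqref{j}, for $g\in u(x)$,
\[
\beta_\alpha(g)(v,Jv)=|\alpha(g)(v)|^2+|\alpha(g)(Jv)|^2 .
\]
So its class is a null vector. Note that $\beta_{j\alpha}=\beta_\alpha$. For a
null ray $\ell$, put
\[
\cH_\ell=\{\alpha\in\cH:[\beta_\alpha]\in\ell\}.
\]

\begin{lemma}\label{ray}
The set $\cH_\ell$ is a $j$-stable complex subspace, and the cup product of any
two of its elements lies in $\C\ell$. If $\alpha,\alpha'\in\cH$ are non zero and
$[\alpha\wedge\alpha']=0$, then they belong to the same $\cH_\ell$.
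\end{lemma}

\begin{proof}
If $b$ spans $\ell$, then $\cH_\ell$ is the kernel of the positive semidefinite
Hermitian form $Q(\alpha\wedge j\alpha',b)$. The assertion on products follows by
polarization. The last one follows from
$Q(\beta_\alpha,\beta_{\alpha'})=-Q(\alpha\wedge\alpha',j\alpha\wedge j\alpha')$.
\end{proof}

\begin{lemma}\label{type}
Suppose that $\ell$ is spanned by a class
$\theta\in H^2(X,\C)\subset H^2(X,\cR)$ and that $\dim\cH_\ell\geqslant3$. Then
$\theta$ is of type $(1,1)$.
\end{lemma}

\begin{proof}
Multiplying Higgs fields by $2$ is a tensor autoequivalence of the category in
(H2). By Tannaka duality it transforms $\rho$ into another Zariski dense
homomorphism $\rho':\Gamma\to G$, with local system of algebras $\cR'$.
Multiplication by $2^p$ on forms of type $(p,q)$ intertwines
$\bar\partial+\vartheta$ with $\bar\partial+2\vartheta$. We obtain an isomorphism
of algebras $H^*(X,\cR)\to H^*(X,\cR')$, which sends $\theta$ to
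\[
\theta'=4\theta^{2,0}+2\theta^{1,1}+\theta^{0,2}.
\]

The products of elements of the image $W'$ of $\cH_\ell$ span $\C\theta'$. As
$\dim W'\geqslant3$, for any two elements of $W'$ there is a non zero element
whose product with both vanishes. By Lemma \ref{ray} applied to $\rho'$, the
space $W'$ lies in the subspace attached to a single null ray $\ell'$, and
$\C\theta'=\C\ell'$. Thus $\theta'$ is proportional to
$j\theta'=\theta^{2,0}+2\theta^{1,1}+4\theta^{0,2}$. Since $Q(\theta,\kappa)>0$,
we have $\theta^{1,1}\neq0$, and therefore $\theta^{2,0}=\theta^{0,2}=0$.
\end{proof}

\section{A quadratic inequality.}

Let $V\subset\cH$ be a $j$-stable subspace of finite dimension $N>0$, and let
$\mu$ be the rank of the cup product $\bigwedge^2V\to H^2(X,\cR)$. This paragraph
proves the following.

\begin{proposition}\label{quad}
If $\dim(V\cap\cH_\ell)\leqslant N/2$ for every null ray $\ell$, then
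$N^2\leqslant6\mu$.
\end{proposition}

\subsection{The energy of a metric.}

By a \emph{metric} on $V$ we mean a Hermitian inner product $h$, linear in the
first variable, for which $j$ is an isometry. Choose an orthonormal basis $(e_a)$
and put
\[
\beta_a=\beta_{e_a},\qquad\theta=\sum_a\beta_a,\qquad
\cE=Q(\theta,\theta)=\sum_{a,b}Q(\beta_a,\beta_b).
\]
The form $\theta$ does not depend on the basis, and all the terms of the last sum
are non negative. The Hermitian form $\alpha\mapsto Q(\beta_\alpha,\theta)$ has
trace $\cE$ with respect to $h$. Let $\lambda$ be its largest eigenvalue.

For $x\in\tilde X$ and $g\in u(x)$, define a real linear map
$\epsilon:T_x\tilde X\to V$ by $\alpha(g)(v)=h(\alpha,\epsilon v)$. Formula
\eqref{j} gives
\begin{equation}\label{eps}
\epsilon(Jv)=j\epsilon v,\qquad\theta(g)(v,w)=2h(j\epsilon v,\epsilon w).
\end{equation}

\begin{lemma}\label{energy}
If $\cE=0$, the image of each map $\epsilon$ lies in a quaternionic line. If
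$\cE>0$, then $\cE^2\leqslant6\mu\lambda^2$.
\end{lemma}

\begin{proof}
Consider the alternating $4$-linear form on $V$
\[
\Phi(\alpha_1,\alpha_2,\alpha_3,\alpha_4)
=Q(\alpha_1\wedge\alpha_2,\alpha_3\wedge\alpha_4).
\]
A quaternionic plane $\Pi\subset V$ has an orthonormal basis
$\xi_1,j\xi_1,\xi_2,j\xi_2$. Let $\tau_\Pi$ be the $4$-linear form obtained by
projecting orthogonally on $\Pi$ and taking the determinant in this basis. It
depends only on $\Pi$ and has norm one. Moreover
\[
\langle\Phi,\tau_\Pi\rangle=Q(\beta_{\xi_1},\beta_{\xi_2}),\qquad
\sum_{a,b}\tau_\Pi(e_a,je_a,e_b,je_b)=8 .
\]

For a $4$-form $\psi$ on $X$ and a unitary frame $(v_k)$, the density of
$\psi\wedge\kappa^{n-2}$ is a fixed positive multiple of
$\sum_{k<k'}\psi(v_k,Jv_k,v_{k'},Jv_{k'})$. Take
$\psi=\alpha_1(g)\wedge\dots\wedge\alpha_4(g)$. By \eqref{eps}, the term of index
$(k,k')$ is the determinant of the inner products of the $\alpha_i$ with
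\[
\epsilon v_k,\quad j\epsilon v_k,\quad\epsilon v_{k'},\quad j\epsilon v_{k'}.
\]
By quaternionic Gram-Schmidt, this is a positive multiple of $\tau_\Pi$ if
$\epsilon v_k,\epsilon v_{k'}$ span a quaternionic plane $\Pi$, and zero
otherwise. Integrating over $g\in u(x)$, over the unitary frames and over $X$, we
find a positive measure $\nu$ on the set of quaternionic planes such that
\[
\Phi=\int\tau_\Pi\,d\nu(\Pi),\qquad\cE=8\int d\nu .
\]
If $\cE=0$, then by continuity $\epsilon v_k$ and $\epsilon v_{k'}$ are always
dependent over the quaternions. This is the first assertion.

Suppose $\cE>0$. For each $\Pi$, Lemma \ref{index} gives
\[
2Q(\beta_{\xi_1},\beta_{\xi_2})
=Q(\beta_{\xi_1}+\beta_{\xi_2},\beta_{\xi_1}+\beta_{\xi_2})
\leqslant\frac{Q(\beta_{\xi_1}+\beta_{\xi_2},\theta)^2}{\cE}
\leqslant\frac{4\lambda^2}{\cE}.
\]
Hence $\|\Phi\|^2=\int\langle\Phi,\tau_\Pi\rangle\,d\nu\leqslant\lambda^2/4$.

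Consider now the square matrix with entries $-\Phi(e_a,e_b,je_c,je_d)$, the rows
being indexed by the pairs $a<b$ and the columns by the pairs $c<d$. Its rank is
at most $\mu$ and its trace is $\cE/2$. Since $(je_c)$ is also an orthonormal
basis, the square of its Hilbert-Schmidt norm is $\binom42\|\Phi\|^2$. For any
matrix, $|\mathrm{trace}|^2$ is at most the rank times the square of this norm.
Thus $\cE^2/4\leqslant6\mu\lambda^2/4$.
\end{proof}

\subsection{The choice of the metric.}

It remains to find metrics for which $\lambda/\cE$ is close to $1/N$. Following
the method of Kempf and Ness [KN], we minimize the energy among the metrics of
determinant one with respect to a fixed metric $h_0$.

\begin{proof}[Proof of Proposition \ref{quad}]
We first show that the infimum $\cE_0$ is positive. Suppose that a sequence of
metrics has energy tending to $0$. Each has an orthonormal basis
$(c_a^{1/2}e_a)$, where $(e_a)$ is orthonormal for $h_0$,
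$c_1\geqslant\dots\geqslant c_N>0$ and $\prod c_a=1$. There is an index
$k\leqslant(N+1)/2$ with $c_kc_{N+1-k}\geqslant1$. Passing to a subsequence, we
may assume that $k$ is constant and that the bases $(e_a)$ converge. The energy
is $\sum c_ac_bQ(\beta_{e_a},\beta_{e_b})$, so in the limit
$Q(\beta_{e_1},\beta_{e_b})=0$ for all $b\leqslant N+1-k$. These $N+1-k>N/2$
independent vectors lie in one $\cH_\ell$, contrary to the hypothesis.

Now take any metric of determinant one, and an orthonormal eigenbasis $(e_a)$ of
the form $Q(\beta_\alpha,\theta)$. The eigenspace of $\lambda$ is $j$-stable; let
$p$ be its dimension. Put $m_a=p/N-1$ on this eigenspace and $m_a=p/N$ elsewhere.
The basis $(e^{tm_a/2}e_a)$ is orthonormal for a metric of determinant one. Since
$e^y\leqslant1+y+y^2$ for $|y|\leqslant1$, we get for $0<t\leqslant1/2$
\[
\cE_0\leqslant\sum_{a,b}e^{t(m_a+m_b)}Q(\beta_a,\beta_b)
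\leqslant\cE-2tp\,(\lambda-\cE/N)+4t^2\cE .
\]
Along a minimizing sequence this gives
$\limsup(\lambda/\cE-1/N)\leqslant2t$ for every such $t$. So $\lambda/\cE\to1/N$,
and Lemma \ref{energy} yields $N^2\leqslant6\mu$.
\end{proof}

\section{From a null ray to a pencil.}

The next result is an analogue, for semisimple coefficients, of Catanese's
isotropic subspace theorem [Cat].

\begin{theorem}\label{pencil}
Let $W\subset\cH_\ell$ be a subspace stable under $j$ and $G$, of finite
dimension at least $4$. There is a pencil $X\to\Sigma$ such that $W$ is contained
in $H^1(\pi_1^{\rm orb}(\Sigma),\cR^{\Gamma_0})$, where $\Gamma_0$ is the kernel
of $\Gamma\to\pi_1^{\rm orb}(\Sigma)$.
\end{theorem}

The proof occupies this paragraph. The forms in $W$ define a foliation, and their
primitives map the space of leaves onto a surface in an affine space. We show that
this surface has no infinitesimal affine symmetry, and deduce that the foliation
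has many compact leaves.

\subsection{A foliation.}

Give $W$ the $L^2$ metric, which is $K$-invariant, and let $\theta$ be the form
of \S3.1. It is $K$-invariant, so it is an ordinary closed $2$-form on $X$. It is
real analytic and its class spans $\ell$. Being fixed by $j$, it is also
$d^c$-closed, so $\theta^{2,0}$ is a holomorphic form. By Lemma \ref{type} this
form is zero. Thus $\theta$ is a real $(1,1)$-form, semipositive by \eqref{eps}.

Since $Q(\theta,\theta)=0$, the image of each map $\epsilon$ lies in a
quaternionic line (Lemma \ref{energy}). If $\xi=\epsilon v\neq0$, the reality of
$\theta$ and \eqref{eps} show that this image is $\mathbb R\xi+\mathbb Rj\xi$.
Hence, on the open set $X_0=\{\theta\neq0\}$, the kernel of $\theta$ is a complex
hyperplane, equal to $\ker\epsilon$ for every $g\in u(x)$. As $u(x)$ is Zariski
dense, it is the common kernel of the forms $\alpha(g)$, for $\alpha\in W$ and
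$g\in G$. Since $\theta$ is closed, its kernel defines a real analytic foliation
of $X_0$ by complex hypersurfaces, and $\theta$ is a transverse area form
invariant under holonomy.

\subsection{An affine action.}

Let $E$ be the dual $G$-module of $W$. Define $F:\tilde X\to E$, up to a
constant, by $\langle dF,\alpha\rangle=\alpha(1)$. Then
$\alpha(g)=\langle dF,R_g\alpha\rangle$, and $F$ is equivariant for an affine
action of $\Gamma$ on $E$ with linear part given by $\rho$. Let
$\hat G\subset\Aff(E)$ be the Zariski closure of this action.

\begin{lemma}\label{transl}
The group $\hat G$ contains all the translations of $E$. In particular
$F(\tilde X)$ spans $E$ as an affine space.
\end{lemma}

\begin{proof}
The translations in $\hat G$ form a $G$-submodule $T$. The group $\hat G/T$ is
reductive, so it fixes a point of $E/T$, which we may take to be the origin. If
$\alpha\in W$ annihilates $T$, then $\langle F(x),R_g\alpha\rangle$ is a section
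of $\cR$ over $X$, with differential $\alpha$. An exact harmonic form is zero, so
$T=E$. Finally, the affine span of $F(\tilde X)$ is $\hat G$-invariant.
\end{proof}

Let $\tilde X_0$ be the preimage of $X_0$. Near $x\in\tilde X_0$, the map $F$ is
a real analytic function of two transverse coordinates. Its two partial
derivatives are independent over $\C$, because $\theta$ is a linear combination of
products of components of $dF$. Its complexification therefore parametrizes a
germ $M_x$ of smooth complex surface at $F(x)$. This germ is constant along the
leaves, and $M_{\gamma x}=\gamma M_x$.

\begin{lemma}\label{nosym}
No non zero affine vector field on $E$ is tangent to $M_x$.
\end{lemma}

\begin{proof}
By analytic continuation, the affine fields $\zeta$ tangent to $M_x$ are those
for which the $\bigwedge^3E$-valued form $\zeta(F)\wedge dF\wedge dF$ vanishes on
all of $\tilde X$. They form a vector space $\mathfrak k$, independent of $x$,
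stable under $\Gamma$ and hence under $\hat G$. If $y\mapsto By+c$ belongs to
$\mathfrak k$, then by Lemma \ref{transl} so do the constant fields $Be$, for
$e\in E$. So it suffices to show that the $G$-module $E_0$ of constant fields in
$\mathfrak k$ is zero.

This module lies in the tangent plane of every $M_x$. Let $W_0\subset W$ be its
annihilator; it is $G$-stable. If $\dim E_0=2$, all the forms in $W_0$ vanish,
whence $\dim W=2$, which is excluded. If $\dim E_0=1$, then $\alpha\wedge\alpha'=0$
for all $\alpha,\alpha'$ in the hyperplane $W_0$. A non zero
$\alpha\in W_0\cap jW_0$ then has $\beta_\alpha=0$, which is absurd.
\end{proof}

\begin{lemma}\label{disc}
There is a disc $\Delta\subset X_0$, transverse to the foliation, which meets each
leaf at most once.
\end{lemma}

\begin{proof}
Let $M$ be a small connected representative of a germ $M_x$. The group $\Aff(E)$
acts algebraically on the variety of $k$-jets of smooth surfaces in $E$. Let
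$\iota$ be the map sending $y\in M$ to the $k$-jet of $M$ at $y$. The field
induced by an affine field $\zeta$ is tangent to $\iota(M)$ at $\iota(y)$ exactly
when the normal component of $\zeta$ along $M$ has zero $k$-jet at $y$. The space
of affine fields is finite dimensional. So by Lemma \ref{nosym} we can choose $k$,
and shrink $M$, so that this happens only for $\zeta=0$. Then no non zero vector
is tangent both to $\iota(M)$ and to an orbit.

Let $Z$ be the Zariski closure of $\Aff(E)\cdot\iota(M)$; it is irreducible. By
Rosenlicht's theorem [Ro] and generic smoothness, there are a smooth invariant
dense open set $Z'\subset Z$ and a smooth morphism $q$ on $Z'$ whose fibers are
the orbits. The set $\iota^{-1}(Z')$ is the complement of a proper analytic subset
of $M$, and $q\circ\iota$ is an immersion on it. It meets the real surface of which
$M$ is the complexification. Thus $q\circ\iota\circ F$ is defined and injective on
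some small transverse disc in $\tilde X_0$. The germs attached to distinct points
of this disc are not affinely equivalent, so these points project to distinct
leaves of $X_0$.
\end{proof}

\subsection{Compact leaves.}

For $t\in\Delta$, let $L_t$ be the leaf through $t$.

\begin{lemma}\label{divisor}
For almost every $t\in\Delta$, the leaf $L_t$ is contained in an irreducible
compact hypersurface $D_t\subset X$, on which $\theta$ restricts to zero.
\end{lemma}

\begin{proof}
The union $U$ of the $L_t$ is open. By Lemma \ref{disc} there is a submersion
$U\to\Delta$ with fibers $L_t$, and $\theta|_U$ is the pull-back of
$\theta|_\Delta$. Let $\phi$ be a bounded Borel function on $\Delta$; pull it back
to $U$ and extend it by zero. It is constant on the leaves, so the current
$\phi\theta$ is closed on $X_0$.

It is even closed on $X$. To see this, take cut-off functions
$\chi_\delta=\chi(|\theta|/\delta)$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on
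$[2,\infty)$. As $|\theta|$ is Lipschitz, the forms $d\chi_\delta\wedge\phi\theta$
are uniformly bounded. They are supported in $\{0<|\theta|\leqslant2\delta\}$, so
they tend to zero in $L^1$.

For every smooth form $\psi$ of degree $2n-2$ on $X$, Fubini's theorem gives
\[
\int_X\phi\,\theta\wedge\psi=\int_\Delta\phi(t)\Big(\int_{L_t}\psi\Big)\theta .
\]
With $\psi=\kappa^{n-1}$, we see that almost every $L_t$ has finite volume. With
$\psi=d\eta$, where $\eta$ runs through a countable $C^1$-dense set, we see that
almost every $L_t$ defines a closed positive current on $X$. Its Lelong number is
at least $1$ along $L_t$. By Siu's theorem [Siu], the set where the Lelong number
of a closed positive $(1,1)$-current is at least $1$ is a proper analytic subset.
One of its components $D_t$ contains $L_t$, and $\theta$ vanishes on the regular
part of $D_t$ by analytic continuation.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{pencil}]
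A hypersurface contains at most countably many leaves, and $H^2(X,\Z)$ is
countable. So there is a non negligible set $B\subset\Delta$ on which the class
$\delta=[D_t]$ is constant, and infinitely many of these $D_t$ are distinct. We
have $Q(\delta,\theta)=0$, hence $Q(\delta,\delta)\leqslant0$. Two distinct
irreducible hypersurfaces which meet have positive product, so the $D_t$, for
$t\in B$, are equal or disjoint.

We now use a standard argument on disjoint divisors (compare [To], [Pe]). Take
three of them, $D_0,D_1,D_2$. By the $\partial\bar\partial$-lemma there are real
potentials $w_k$ with $i\partial\bar\partial w_k=D_k-D_0$ as currents, for $k=1,2$.
The form $\partial w_k$ is closed and meromorphic, with simple poles along
$D_k\cup D_0$. The function $w_k$ is pluriharmonic near each of the other $D_t$,
hence constant on it. So $\partial w_k\wedge\theta$ vanishes on a non negligible
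set, and therefore identically. Consequently $\partial w_1=f\,\partial w_2$ for a
meromorphic function $f$, which is not constant since it has a pole along $D_1$.
Differentiating, we get $df\wedge\partial w_2=0$, whence $df\wedge\theta=0$.

The class of a general level divisor of $f$ is thus orthogonal to $\theta$, and
has non positive square. So two general level divisors are disjoint, and
$f:X\to\mathbb P^1$ is holomorphic. Let $\pi:X\to\Sigma$ be its Stein
factorization, $\Sigma$ being marked with the multiplicities of the fibers. The
kernel $\Gamma_0$ of the surjection $\Gamma\to\pi_1^{\rm orb}(\Sigma)$ is the image
of the fundamental group of any smooth fiber [CKO]. Being normal, it preserves
each component of the preimage in $\tilde X$ of each smooth fiber. The map $F$ is
constant on these components. So $\Gamma_0$ fixes $F(\tilde X)$ pointwise, and acts
trivially on $E$ by Lemma \ref{transl}.

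The affine action therefore factors through $\pi_1^{\rm orb}(\Sigma)$. Each
$\alpha\in W$ is the image of its class $[dF]\in H^1(\Gamma,E)$ under the
$\Gamma$-map $E\to\cR$ given by $y\mapsto(g\mapsto\langle y,R_g\alpha\rangle)$. This
proves the required inclusion.

Finally, if $\Sigma$ were not hyperbolic, its group would contain a two-generator
abelian subgroup of finite index. The identity component of $\hat G$ would be
commutative, with unipotent part of dimension at most $2$. But it contains $E$,
whose dimension is at least $4$.
\end{proof}

\section{The sporadic representations of a K\"ahler group.}

\subsection{Proof of the main theorem.}

Let $G$ be the Zariski closure of the image of $\Gamma$ in
$\prod_{\sigma\in S}GL(\sigma)$. It has a faithful semisimple representation, so it
is reductive. Let $\cR_S\subset\cR$ be the span of the matrix coefficients of the
elements of $S$. As $S$ is closed under duality, $\cR_S$ is stable under $*$ and
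isomorphic to $\bigoplus_S\sigma^{\oplus d_\sigma}$ as a $\Gamma$-module. The space
$V$ of harmonic $1$-forms with values in $\cR_S$ is thus stable under $j$ and $G$,
and has dimension $N=b_1(S)$. The cup product on $V$ factors through
$H^2(\Gamma,\cR_{S\otimes S})$, so its rank satisfies $\mu\leqslant b_2(S\otimes S)$.

We may assume $N>0$. If the hypothesis of Proposition \ref{quad} holds, we are in
the first case of the theorem. Otherwise there is a ray $\ell$ such that
$W=V\cap\cH_\ell$ has dimension greater than $N/2$. It is unique, because the
subspaces attached to distinct rays meet only in $0$. The group $K$ preserves $j$,
$Q$, $\kappa$ and the product, so it preserves $W$; by Zariski density, so does $G$.

The dimensions of $V$ and $W$ are even. If $\dim W=2$, then $N=2$ and
$\mu\geqslant1$, so the first case holds again. If $\dim W\geqslant4$, Theorem
\ref{pencil} gives a pencil $\pi$ with $\dim W\leqslant b_1^\pi(S)$. It remains to
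bound $c=N-\dim W$, which we may assume positive. Choose a $j$-stable complement
$V'$ of $W$, and a $j$-stable subspace $W'\subset W$ of dimension $c$. Put
$V''=V'\oplus W'$. A subspace $V''\cap\cH_{\ell'}$ of dimension greater than $c$
would meet $W'$ non trivially. This would force $\ell'=\ell$, whereas
$V''\cap\cH_\ell=W'$. So Proposition \ref{quad} applies to $V''$ and gives
$(2c)^2\leqslant6\mu$. This is the second case.

For any module $M$, the group $H^2(\Gamma,M)$ embeds in the second cohomology of a
presentation complex, so its dimension is at most $r\dim M$. Hence
$b_2(S\otimes S)\leqslant r|S\otimes S|$, and \eqref{main} follows in both cases.
\hfill$\Box$

\subsection{Proof of the corollaries.}

\emph{Corollary A.} Use a Euclidean norm invariant under the Weyl group, and let
$S_R=\{V_\lambda:|\lambda|\leqslant R\}$. By Zariski density these modules are
irreducible and distinct for $\Gamma$. The set $S_R$ is closed under duality, and
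$S_R\otimes S_R\subset S_{2R}$. Write $\dim G=l+2p$. Weyl's formula gives
$\dim V_\lambda=O(R^p)$ on $S_{2R}$, so $|S_{2R}|=O(R^{l+2p})$. Now \eqref{main}
gives the first assertion. At distance at least $\varepsilon R$ from the walls,
Weyl's formula gives $\dim V_\lambda\geqslant c(\varepsilon R)^p$, whence the second.
The remaining weights form a proportion $O(\varepsilon)$ of $S_R$ for large $R$, so
the sporadic ones have density zero. If $G$ is simple and adjoint, every non
trivial $V_\lambda$ is faithful, which gives the last assertion.

\emph{Corollary B.} Take for $S$ all the irreducible representations of $G$. Then
$|S\otimes S|=|G|$, and $b_1(S)=b_1(X')$ by Shapiro's lemma.

\emph{Corollary C.} Take for $S$ the $\varphi(m)$ Galois conjugates of the
character. They are all sporadic, since $s$ is invariant under the automorphisms of
the field $\C$. The set $S\otimes S$ consists of powers of the character, so
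$|S\otimes S|\leqslant m$. \hfill$\Box$

\subsection{Examples.}

\begin{example}\label{ex1}
Let $C$ be a curve of genus $2$, and $Y$ a K3 surface with a fixed point free
involution. Let $X$ be the quotient of $C\times C\times Y$ by the involution which
also exchanges the two copies of $C$. Then $\Gamma=\pi_1(C)\wr\Z/2$. A cocompact
Fuchsian group contains no pair of commuting infinite normal subgroups. Since the
two factors are conjugate in $\Gamma$, it follows that $X$ has no pencil. If $H$ is
normal of index $k$ in $\pi_1(C)$, then $H\times H$ is normal of index $2k^2$ in
$\Gamma$, and its first Betti number is $4k+4$. So the exponent $1/2$ in Corollary B
cannot be lowered.
\end{example}

\begin{example}\label{ex2}
Let $m$ be an odd prime, $\zeta=e^{2i\pi/m}$, and let $A$ be an abelian variety
with lattice $\Z[\zeta]$ and complex multiplication by this ring. Let $\Z/m$ act
on $A$ by $\zeta$, and on an elliptic curve by a translation of order $m$. The
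quotient of the product has fundamental group $(\Z[\zeta]\rtimes\Z)\times\Z$. This
group is virtually abelian, so there is no pencil. With $a_k=t^kat^{-k}$, it has
the presentation
\[
\big\langle a,t,z\ \big|\ a_0a_1\cdots a_{m-1},\ [a,z],\ [t,z],\
[a,a_k]\ \ (1\leqslant k\leqslant\tfrac{m-1}2)\big\rangle ,
\]
with $r=(m+5)/2$ relations. It acts on $\C$ without fixed point by $a(w)=w+1$,
$t(w)=\zeta w$, $z(w)=w$. The linear part is a sporadic character of order
$m=2r-5$.
\end{example}

\begin{example}
No bound as in Corollary C holds uniformly over all fields. The finite group
$\mathbb F_p\rtimes\mathbb F_p^*$ is a K\"ahler group by a theorem of Serre, and has
a presentation with three relations. Its action on the affine line gives an
$\mathbb F_p$-valued character of order $p-1$ with non zero first cohomology. We do
not know whether the main theorem itself has an analogue in positive
characteristic.
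\end{example}

\section{Bibliography.}

\begin{description}
\item[{[Am]}] J. Amor\'os, On the Malcev completion of K\"ahler groups. Comment.
Math. Helv. 71 (1996).
\item[{[Be]}] A. Beauville, Annulation du $H^1$ pour les fibr\'es en droites
plats. Lecture Notes in Math. 1507, Springer (1992).
\item[{[Ca]}] F. Campana, Ensembles de Green-Lazarsfeld et quotients r\'esolubles
des groupes de K\"ahler. J. Algebraic Geom. 10 (2001).
\item[{[Cat]}] F. Catanese, Moduli and classification of irregular K\"ahler
manifolds (and algebraic varieties) with Albanese general type fibrations. Invent.
Math. 104 (1991).
\item[{[CKO]}] F. Catanese, J. Keum, K. Oguiso, Some remarks on the universal
cover of an open K3 surface. Math. Ann. 325 (2003).
\item[{[Co]}] K. Corlette, Flat $G$-bundles with canonical metrics. J.
Differential Geom. 28 (1988).
\item[{[De]}] T. Delzant, Trees, valuations and the Green-Lazarsfeld set. Geom.
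Funct. Anal. 18 (2008); arXiv:math/0702477.
\item[{[DL]}] J. Du, S. Ling, Algebraic surfaces of general type with $p_g=2q-3$.
arXiv:2612.04806.
\item[{[GL]}] M. Green, R. Lazarsfeld, Deformation theory, generic vanishing
theorems, and some conjectures of Enriques, Catanese and Beauville. Invent. Math.
90 (1987).
\item[{[Gr]}] M. Gromov, Sur le groupe fondamental d'une vari\'et\'e
k\"ahl\'erienne. C. R. Acad. Sci. Paris 308 (1989).
\item[{[Ha]}] R. Hain, The Hodge de Rham theory of relative Malcev completion.
Ann. Sci. \'Ecole Norm. Sup. 31 (1998).
\item[{[KN]}] G. Kempf, L. Ness, The length of vectors in representation spaces.
Lecture Notes in Math. 732, Springer (1979).
\item[{[LS]}] Y. Liu, A. Suciu, Twisted homology jump loci, twisted Alexander
polynomials, and $\Sigma$-invariants. arXiv:2605.28595.
\item[{[L\"u]}] W. L\"uck, Approximating $L^2$-invariants by their
finite-dimensional analogues. Geom. Funct. Anal. 4 (1994).
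\item[{[Ma]}] S. Marshall, Endoscopy and cohomology growth on $U(3)$. Compositio
Math. 150 (2014).
\item[{[Pe]}] J. V. Pereira, Fibrations, divisors and transcendental leaves. J.
Algebraic Geom. 15 (2006).
\item[{[Ra]}] M. S. Raghunathan, On the first cohomology of discrete subgroups of
semi-simple Lie groups. Amer. J. Math. 87 (1965).
\item[{[Ro]}] M. Rosenlicht, A remark on quotient spaces. An. Acad. Brasil. Ci. 35
(1963).
\item[{[SX]}] P. Sarnak, X. Xue, Bounds for multiplicities of automorphic
representations. Duke Math. J. 64 (1991).
\item[{[Si1]}] C. Simpson, Higgs bundles and local systems. Publ. Math. IH\'ES 75
(1992).
\item[{[Si2]}] C. Simpson, Subspaces of moduli spaces of rank one local systems.
Ann. Sci. \'Ecole Norm. Sup. 26 (1993).
\item[{[Siu]}] Y.-T. Siu, Analyticity of sets associated to Lelong numbers and the
extension of closed positive currents. Invent. Math. 27 (1974).
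\item[{[To]}] B. Totaro, The topology of smooth divisors and the arithmetic of
abelian varieties. Michigan Math. J. 48 (2000).
\item[{[Tr]}] Q.-A. Tran, Rank two cohomology jump loci on projective varieties.
arXiv:2610.36251.
\end{description}

\end{document}
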